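\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Ga}{\Gamma}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cs}{{\cal C}}
\newcommand{\Ds}{{\cal D}}
\newcommand{\Os}{{\cal O}}
\newcommand{\Ks}{{\cal K}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Mon}{\mathbb{M}}
\newcommand{\Wd}{\mathbb{T}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\ex}{{\rm e}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\Tot}{{\rm Tot}\,}
\newcommand{\Tor}{{\rm Tor}}

\begin{document}

\begin{center}
{\large\bf DEPOTS AND THE STABLE HOMOTOPY TYPE OF\\
CONFIGURATION SPACES ON GRAPHS}
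\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The safe states of $N$ robots on a network of guidepaths form the
configuration space of $N$ points on a graph. We give a formula for the
stable homotopy type of this space, up to cancellation of wedge summands,
for every graph and every $N$, with or without labels. It is written in
terms of a zone-controlled system in which each edge carries at most one
robot and each junction has a depot. On the level of Betti numbers, its
terms factor over the blocks of the graph. This gives closed expressions
for all Betti numbers of the pure braid groups of all trees, and of a
larger class of graphs. The formula also proves the conjecture of Hainaut,
Knudsen and Wawrykow on multiplicities of representations, and shows that
the torsion in the homology of the pure braid groups of a fixed graph has
bounded exponent.
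\end{abstract}

% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&
\section{Zones and Depots in Manufacturing}
% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&

\subsection{Background}

Suppose that $N$ Automated Guided Vehicles run on a network of tracks,
modeled by a finite graph $\Ga$. Their collision-free states form the space
\[
\Cs^N(\Ga):=\{(y_1,\ldots,y_N)\in\Ga^N : y_i\neq y_j \mbox{ for } i\neq j\}.
\]
Ghrist \cite{Ghr01} proposed these spaces as an alternative to {\em zone
control}, which cuts the network into zones and admits one vehicle to each.
He asked for their classification. He proved that they are aspherical, so
that their homology is that of the pure braid groups of $\Ga$. He bounded
their dimension by the number of {\em essential} vertices, those of valency
at least three. He also computed the homotopy type when $\Ga$ is a star.

For unlabeled points much is now known. Ko and Park \cite{KP12} found the
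first homology for all graphs. The Betti numbers are known for trees
\cite{MS17,Ram18}, and are eventually polynomial in $N$ for all graphs
\cite{ADK20}. An \cite{An26} has recently found torsion of every order, along
with splitting formulae for attaching a leaf or a loop.

The labeled spaces have been far less tractable. Gal \cite{Gal01} computed
their Euler characteristics. Chettih and L\"utgehetmann \cite{CL18} proved
that the homology is torsion-free for trees with loops and gave generators
for it, but not its rank. The best general result is that of Hainaut,
Knudsen and Wawrykow \cite{HKW25}, who found the leading term of the Betti
numbers as $N\to\infty$. They explain the obstacle to going further: vehicles
queued on an edge remember their order, and the algebra of such queues is not
Noetherian (see also \cite{Waw24}).

We show that the queues can be split off exactly. What remains is, somewhat
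unexpectedly, a zone-controlled system.

\subsection{Guidepath Networks with Depots}

To treat labeled and unlabeled points together, let $X=\{x_1,x_2,\ldots\}$ be a
set of {\em colors}, and let $\Mon$ be the monoid of monomials in these
commuting variables. A monomial $\alpha$ of degree $N$ prescribes a coloring of
$N$ points. Let $\Cs^\alpha(\Ga)$ be the quotient of $\Cs^N(\Ga)$ by the
permutations which preserve color. Thus $\alpha=x_1\cdots x_N$ gives
$\Cs^N(\Ga)$, and $\alpha=x_1^N$ gives the unlabeled space.

Let $G$ be a finite graph, with each edge cut at its midpoint into two
half-edges. A point in the interior of a half-edge at a vertex $v$ is {\em in
transit at $v$}. The {\em depot space} $\Ds^\alpha(G)$ consists of the colored
configurations which obey three rules:
\begin{enumerate}
\item each vertex is a depot, holding any number of points in no order;
\item each open edge holds at most one point;
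\item at each vertex, at most one point is in transit.
\end{enumerate}
It is a finite cube complex, with one coordinate for each point in transit. For
sets of vertices $A\subset Z$, let $\Ds^\alpha_{Z,A}(G)$ be the subspace in which
no point is in transit at $Z-A$, while at each vertex of $A$ a point is held at
the center of a half-edge. Depots are a restricted form of the {\em sinks}
introduced in \cite{CL18} and studied by Ramos \cite{Ram19}.

Let $\Ks$ be the group generated by the finite spectra, with wedge as sum and
with no other relations. It is a ring under the smash product. Two finite
spectra have the same class exactly when they become equivalent after wedging
with a third. The class therefore determines the integral homology, and every
other invariant which is additive on wedges. Write $q\in\Ks$ for the class of
$S^1$. For a family $K=(K^\alpha)_{\alpha\in\Mon}$ of finite spectra put
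\[
\cl{K}:=\sum_\alpha [K^\alpha]\,\alpha\in\Ks[[x_1,x_2,\ldots]] .
\]
A space is always replaced by its suspension spectrum, with a disjoint
basepoint added. Set $p:=\sum_c x_c$ and $\sigma:=\sum_\alpha\alpha$. The basic
invariant of this paper is
\begin{equation}\label{eq_E}
E(G):=\sum_{A\subset Z}(-1)^{|A|}\,q^{|Z|}\,\cl{\Ds_{Z,A}(G)},
\end{equation}
where $Z$ runs over all sets of vertices of $G$. The empty graph has $E=1$.

Two ring homomorphisms turn such series into familiar ones. The first, given a
field, sends a spectrum to its Poincar\'e polynomial in $q$. The second sends a
symmetric series $f$ to $\sum_N f_N\,t^N/N!$, where $f_N$ is the coefficient of
$x_1\cdots x_N$. It takes $p$ to $t$ and $\sigma$ to $\ex^t$. We call the result of
applying both the {\em labeled series}. Writing $b_i$ for Betti numbers, the
labeled series of $\cl{\Cs(\Ga)}$ is
\[
P_\Ga(q,t):=\sum_{i,N}b_i(\Cs^N(\Ga))\,q^i\,\frac{t^N}{N!}.
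\]
The simplest example is a single track between two depots.

\begin{lemma}\label{lem_Edge}
If $G$ is one edge with ends $u\neq w$, the labeled series of $E(G)$ is
$(1+q)\,\ex^t\,\bigl(1+q(1-t)\ex^t\bigr)$.
\end{lemma}
\pf
There are $2^N$ ways to park $N$ labeled points in two depots, and the points
cross one at a time. So $\Ds(G)$ is the 1-skeleton of the $N$-cube, with
series $(1+q)\ex^t+q(t-1)\ex^{2t}$. For $Z=\{u\}$, the space with $A=\emptyset$
retracts onto the $2^N$ parked states, and the space with $A=Z$ consists of
$N2^{N-1}$ points. These contribute $q(1-t)\ex^{2t}$, as does $Z=\{w\}$. For
$Z=\{u,w\}$ all four spaces are discrete, and they contribute
$q^2(1+t-2t)\ex^{2t}$. Now add.
\qed

Our main result, Theorem~\ref{thm_Main}, expresses $\cl{\Cs(\Ga)}$ through the
invariants $E(G)$ of the subgraphs spanned by essential vertices. In
Section~\ref{sec_Trees} we factor these invariants over blocks. For a tree, the
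outcome is that Lemma~\ref{lem_Edge} determines every Betti number for every $N$
(Corollary~\ref{cor_Tree}). Examples are collected in Section~\ref{sec_Ex}.

These results fall short of the classification asked for in \cite{Ghr01}. They
concern stable types, not the braid groups themselves, and we evaluate $E$ in
closed form only on blocks with at most two vertices.

% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&
\section{Configuration spaces of graphs}
% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&

From now on $\Ga$ is a finite connected graph with at least one essential vertex
and no vertex of valency two. Loops and multiple edges are allowed. Let $W$ be
the set of essential vertices, $V=|W|$, and $d_v$ the valency of $v$. For
$Z\subset W$, let $G_Z$ be the subgraph spanned by $W-Z$, and let $\Lambda(Z)$ be
the number of edges of $\Ga$ with no end in $W-Z$.

We work in the stable $\infty$-category of $\Mon$-graded spectra \cite{Lur17}, and
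write $\Sp[F]$ for the wedge of 0-spheres indexed by a graded set $F$. Every object
below is finite in each degree.

For a finite set $U$, a {\em $U$-cube} $Y$ is a diagram of graded spectra $Y(A)$,
$A\subset U$, with maps $\del_v:Y(A)\to Y(A-v)$. Its total cofiber, the iterated
cofiber in all directions, is $\Tot Y$. For $A\subset Z\subset U$, the face
$Y_{Z,A}$ is the $(U-Z)$-cube $B\mapsto Y(A\cup B)$. In analogy with
(\ref{eq_E}), put
\[
\eps(Y):=\sum_{A\subset Z\subset U}(-1)^{|A|}\,q^{|Z|}\,\cl{\Tot Y_{Z,A}}.
\]
For each $v\in U$ we may regard $Y$ as a map $\del_v:Y_1\to Y_0$ of $(U-v)$-cubes.

\begin{lemma}\label{lem_Vanish}
The invariant $\eps$ is additive on wedges. It vanishes if, for some $v$, the map
of cubes $\del_v:Y_1\to Y_0$ has a section.
\end{lemma}
\pf
Additivity is clear. Group the terms of $\eps$ into triples $(Z,A)$,
$(Z\cup v,A)$, $(Z\cup v,A\cup v)$ with $v\notin Z$. Let $f:C_1\to C_0$ be the map
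induced by $\del_v$ on the total cofibers of the $(Z,A)$-faces of $Y_1$ and $Y_0$.
The triple contributes $(-1)^{|A|}q^{|Z|}$ times
\begin{equation}\label{eq_Triple}
\cl{{\rm cofiber}(f)}+q\cl{C_0}-q\cl{C_1}.
\end{equation}
This is zero if $f$ is an equivalence, and also if $C_0=0$. If $\del_v$ has a
section, then $Y$ is the wedge of a cube in which $\del_v$ is an equivalence and
a cube in which $Y_0=0$.
\qed

Cube complexes give rise to cubes as follows. A parallel pair
$f,g:P_1\rightrightarrows P_0$ in a stable category determines the arrow
$f-g:P_1\to P_0$, namely the fiber of the map from $P_0$ to the homotopy
coequalizer. This construction is functorial and commutes with exact functors.
Suppose that the coordinates of each cell of a cube complex are indexed by a
subset $A\subset U$, compatibly with faces. The complex is then the iterated
homotopy coequalizer of its sets of cells $F(A)$ along the two face maps in each
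direction. Taking differences in each direction gives a $U$-cube
$A\mapsto\Sp[F(A)]$, whose total cofiber is the suspension spectrum of the complex.
For $\Ds(G)$, the faces of this cube correspond to the spaces $\Ds_{Z,A}(G)$. So
its invariant $\eps$ is $E(G)$.

We use the following model of \'Swi\k{a}tkowski \cite{Swi01}. It is stated there for
unlabeled points, and it lifts to the covering spaces $\Cs^\alpha(\Ga)$; see
\cite{Lut14,CL18}. The space $\Cs^\alpha(\Ga)$ is homotopy equivalent to a cube complex
whose cells consist of the following data, with total color content $\alpha$:
\begin{itemize}
\item on each edge, a word in the colors;
\item at each $v\in W$, either nothing, or a color $x$, or a pair $(x,h)$ of a color
and a half-edge at $v$.
\end{itemize}
Each pair $(x,h)$ is a coordinate. One of its faces leaves $x$ at $v$. The other
empties $v$ and attaches $x$ to the word on the edge of $h$, at the end given by $h$.

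We now separate the contributions of the vertices, as in \cite{ADK19,HKW25}. Let
$\Wd$ be the set of words, and let $\Bb$ be the product of one copy of $\Wd$ for
each edge. Write $x_h$ for the operator on $\Bb$ which attaches the letter $x$ at
the half-edge $h$. Operators at distinct half-edges commute. Let $\Aa_v$ be the
product, over the half-edges $h$ at $v$, of the free monoids on the symbols $x_h$,
and put $R_v=\zed[\Aa_v]$. These monoids act on $\Bb$ from the left, and the
actions for distinct vertices commute.

A {\em vertex datum} at $v$ is a degree-preserving map $P_1\to P_0$ of free graded
right $R_v$-modules, with finitely many generators in each degree. Homotopy classes
of maps between free $\Sp[\Aa_v]$-modules correspond bijectively to maps between
their $\pi_0$. A vertex datum therefore lifts to an arrow of free
$\Sp[\Aa_v]$-modules, uniquely up to equivalence, and isomorphisms and direct sums
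of data lift as well. Given data $M_v$ for the vertices in a set $U$, we obtain the
$U$-cube
\begin{equation}\label{eq_Cube}
\Bigl(\bigotimes_{v\in U}M_v\Bigr)\otimes_{\Sp[\prod_{v\in U}\Aa_v]}\Sp[\Bb],
\end{equation}
which is additive in each $M_v$. Two data will be used.
\begin{itemize}
\item The {\em standard datum}. Here $P_0$ is free on $1$ and the symbols $[x]$,
$x\in X$. The module $P_1$ is free on the pairs $(x,h)$, and
$(x,h)\mapsto 1\cdot x_h-[x]$.
\item The {\em depot datum}. Here $P_0$ is free on the symbols $[s]$, $s\in\Mon$.
The module $P_1$ is free on the triples $(x,h,s)$, and
$(x,h,s)\mapsto[s]\,x_h-[xs]$.
\end{itemize}
With the standard data at all vertices of $W$, the cube (\ref{eq_Cube}) is the cube
of \'Swi\k{a}tkowski's complex. Its total cofiber thus has class $\cl{\Cs(\Ga)}$.

The next two lemmas say that an essential vertex can stand in for a depot. The
idea that it can imitate a sink appears, for the H-graph, in \cite{CL18}.

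\begin{lemma}\label{lem_Coker}
If $d_v\geq3$, the standard datum and the depot datum have isomorphic cokernels.
Both are $\zed[\Mon]$, with $x_h$ acting as multiplication by $x$.
\end{lemma}
\pf
For the depot datum this is immediate from the relations. The standard datum has
cokernel $R_v/J$, where $J$ is the right ideal generated by the elements
$x_h-x_{h'}$. Given $h$, choose $h',h''$ so that all three half-edges are distinct.
For any colors $x,y$,
\[
[x_h,y_h]=[x_h-x_{h'},\,y_h-y_{h''}]\in J .
\]
The commutator of a generator of $R_v$ with $x_h-x_{h'}$ is either zero or, up to
sign, an element of this form. Hence $J$ is a two-sided ideal which contains all
commutators of generators, and $R_v/J=\zed[\Mon]$.
\qed

\begin{lemma}\label{lem_Fitting}
The invariant $\eps$ of the cube (\ref{eq_Cube}) depends only on the cokernels of
the data $M_v$.
\end{lemma}
\pf
This is Fitting's classical comparison of two presentations of a module. Let
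$f:L\to Q$ and $f':L'\to Q$ be maps from free modules, with the same image. Each
lifts through the other. So the maps $(f,0)$, $(f,f')$ and $(0,f')$ from
$L\oplus L'$ to $Q$ differ by triangular automorphisms of $L\oplus L'$.

Let $M=(P_1\to P_0)$ and $M'=(P_1'\to P_0')$ have the same cokernel. Apply this
remark to the projections of $P_0$ and $P_0'$ onto that cokernel. It shows that,
after an automorphism of $P_0\oplus P_0'$, the maps $M\oplus{\rm id}_{P_0'}$ and
${\rm id}_{P_0}\oplus M'$ have the same image. Apply the remark again to these two
maps. We obtain an isomorphism of data
\[
M\oplus{\rm id}_{P_0'}\oplus(L'\to0)\;\cong\;M'\oplus{\rm id}_{P_0}\oplus(L\to0),
\]
with $L=P_1\oplus P_0'$ and $L'=P_0\oplus P_1'$. Each of the added summands has a
section, so by Lemma~\ref{lem_Vanish} it contributes nothing to $\eps$. Now change
the data one vertex at a time.
\qed

Once the depots are in place, the queues split off. The following is the key step.
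It needs no assumption on valencies.

\begin{lemma}\label{lem_Queue}
Let $U$ be a set of vertices in any finite graph. Let $G$ be the subgraph spanned
by $U$, and let $\Lambda$ be the number of edges with no end in $U$. The cube $Y$
obtained from the depot data at the vertices of $U$ satisfies
\[
\eps(Y)=(1-p)^{-\Lambda}\,E(G).
\]
\end{lemma}
\pf
For an edge $e$, let $I_e$ be the set of its half-edges at vertices of $U$, and put
$n_e=|I_e|\in\{0,1,2\}$. For $J\subset I_e$ define
\[
F_e(J):=\Mon^U\times X^J\times\Wd .
\]
An element records the contents of the depots, a color in transit on each
half-edge of $J$, and the word on $e$. For $h\in J$ there are two maps
$F_e(J)\to F_e(J-h)$. The first attaches the color in transit to the word at $h$,
and the second puts it into the depot at $h$. These maps are $\Mon^U$-equivariant,
and those for distinct half-edges commute. Taking differences, we obtain an
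$I_e$-cube $D_e$ of free modules over the commutative ring spectrum
$\Os=\Sp[\Mon^U]$.

The tensor product $D$ of the $D_e$ over $\Os$ is a cube indexed by all the
half-edges at $U$. The cube $Y$ is obtained from $D$ by retaining, in the
directions belonging to each vertex $v$, only the arrow
\begin{equation}\label{eq_Star}
\bigvee_{h\ {\rm at}\ v}D(\{h\})\longrightarrow D(\emptyset).
\end{equation}
Indeed, before differences are taken, both come from the same diagram of sets. In
particular $Y$ is additive in each $D_e$. An edge with $n_e=0$ merely contributes
a factor $\Sp[\Wd]$, whose class is $(1-p)^{-1}$.

Suppose that $n_e\geq1$. Call an element of $F_e(J)$ {\em short} if its word has
length less than $n_e-|J|$. Both face maps preserve shortness, so the short elements
define a cube $D_e^{\rm s}$ with a map to $D_e$. Let $D_e^{\rm c}$ be the constant cube
with value $D_e(I_e)$. Since $I_e$ is the initial vertex of the cube, there is a
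canonical map $D_e^{\rm c}\to D_e$. We claim that
\begin{equation}\label{eq_Split}
D_e^{\rm s}\vee D_e^{\rm c}\longrightarrow D_e
\end{equation}
is an equivalence.

At each $J$ this is a map between wedges of 0-spheres, so it suffices to check
$H_0$. Consider the image of a basis element under $D_e(I_e)\to D_e(J)$. Its
leading term is obtained by attaching to the word the colors in transit on $I_e-J$.
All the other terms have shorter words. The leading terms run exactly once through
the elements of $F_e(J)$ with words of length at least $n_e-|J|$, which are the
elements that are not short. Thus (\ref{eq_Split}) is unitriangular on $H_0$, and
the claim follows.

Use (\ref{eq_Split}) on every edge with $n_e\geq1$ to expand $Y$ as a wedge. Suppose
that a summand involves some $D_e^{\rm c}$, and choose $h\in I_e$, at the vertex $v$
say. In this summand the component $D(\{h\})\to D(\emptyset)$ of (\ref{eq_Star}) is
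an equivalence of $(U-v)$-cubes. So $\del_v$ has a section, and the summand
contributes nothing to $\eps$.

One summand remains. In it, the edges with $n_e=1$ are empty, and those with $n_e=2$
carry at most one point, counting points in transit. Apart from the factors
$\Sp[\Wd]$, this is the cube of $\Ds(G)$.
\qed

\begin{thm}\label{thm_Main}
For every graph $\Ga$ as above, the identity
\begin{equation}\label{eq_Main}
\cl{\Cs(\Ga)}=\sum_{Z\subset W}
\frac{q^{|Z|}\prod_{v\in Z}\bigl((d_v-1)p-1\bigr)}{(1-p)^{\Lambda(Z)}}\;E(G_Z)
\end{equation}
holds in $\Ks[[x_1,x_2,\ldots]]$.
\end{thm}
\pf
Let $Y^Z$ be the cube (\ref{eq_Cube}) formed from the standard data at the vertices
of $U=W-Z$. By Lemmas~\ref{lem_Coker}, \ref{lem_Fitting} and \ref{lem_Queue},
\[
\eps(Y^Z)=(1-p)^{-\Lambda(Z)}E(G_Z).
\]
On the other hand, the generators of $P_0$ in the standard datum are counted by
$1+p$, and those of $P_1$ by $d_vp$. The face $(Y^Z)_{Z',A}$ is therefore a wedge of
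copies of $Y^{Z\cup Z'}$, shifted in $\Mon$-degree, and counted by
$(1+p)^{|Z'-A|}\prod_{v\in A}d_vp$. Put $a_v:=q\bigl((d_v-1)p-1\bigr)$. Summing over
$A$ gives
\[
\eps(Y^Z)=\sum_{Z'\subset W-Z}\;\prod_{v\in Z'}(-a_v)\;\cl{\Tot Y^{Z\cup Z'}}.
\]
Multiply by $\prod_{v\in Z}a_v$ and sum over $Z$. The coefficient of
$\cl{\Tot Y^{Z''}}$ on the right is $\prod_{v\in Z''}(a_v-a_v)$. So only
$\cl{\Tot Y^\emptyset}=\cl{\Cs(\Ga)}$ survives.
\qed

The earlier general results can be seen in (\ref{eq_Main}). On Euler
characteristics, where $q=-1$, the expression (\ref{eq_Triple}) vanishes. Only
$Z=W$ then contributes, and we recover Gal's formula
\[
P_\Ga(-1,t)=\frac{\prod_{v\in W}\bigl(1-(d_v-1)t\bigr)}{(1-t)^{\Lambda(W)}}.
\]
The leading terms found in \cite{HKW25} are those which the sets with $|Z|=i$
contribute to the coefficient of $q^i$.

Points can be added to a depot freely. The depot spaces thus carry the Noetherian
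structure which the spaces $\Cs^N(\Ga)$ lack, as Ramos observed for sinks
\cite{Ram19}. Theorem~\ref{thm_Main} transfers its consequences to $\Cs^N(\Ga)$. The
first of these was conjectured in \cite[\S1.3]{HKW25}.

\begin{cor}\label{cor_Mult}
Fix $i$ and a partition $\lambda$. The multiplicity in $H_i(\Cs^N(\Ga);\rat)$ of the
irreducible representation of the symmetric group indexed by
$(N-|\lambda|,\lambda_1,\lambda_2,\ldots)$ is a polynomial in $N$ for large $N$.
\end{cor}
\pf
Let $\lambda$ have $m-1$ parts, and set all colors after $x_m$ equal to zero. The
rational cellular chains of $\Ds_{Z,A}(G)$ form a complex of finitely generated
graded modules over a polynomial ring, with one variable for each color and each
depot. By (\ref{eq_Main}), the series $\sum_\alpha b_i(\Cs^\alpha(\Ga))\,\alpha$ is
therefore a polynomial divided by a power of $(1-p)\prod_{c\leq m}(1-x_c)$.

The coefficient of a fixed monomial in $x_2,\ldots,x_m$ is then a rational function
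of $x_1$ with no pole except at $1$. So $b_i(\Cs^\alpha(\Ga))$ is eventually
polynomial in $N$ when only the exponent of $x_1$ varies. This Betti number is the
dimension of the invariants of a Young subgroup in $H_i(\Cs^N(\Ga);\rat)$. By the
Jacobi--Trudi formula, the multiplicity is a signed sum of at most $m!$ such
dimensions, with the exponents of $x_2,\ldots,x_m$ independent of $N$.
\qed

\begin{cor}\label{cor_Torsion}
There is a positive integer, depending only on $\Ga$, which annihilates the torsion
subgroup of $H_i(\Cs^N(\Ga);\zed)$ for all $i$ and $N$.
\end{cor}
\pf
Let ${\rm FI}_d$ be the category of finite sets and injections, with the complement of
the image partitioned into $d$ numbered parts. Over $\zed$, submodules of finitely
generated ${\rm FI}_d$-modules are finitely generated \cite[\S7.1]{SS17}.

Suppose that $G$ has $d\geq1$ vertices. Adding points to depots makes the chains of
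the labeled spaces $\Ds_{Z,A}(G)$ a bounded complex of ${\rm FI}_d$-modules, generated
by the states with empty depots. These states are finite in number, by rule 2. The
torsion in the homology is thus a finitely generated submodule, and has finite
exponent.

Let $n$ be a common exponent for the finitely many families which occur in
(\ref{eq_Main}). For a prime power $r$, the number of summands $\zed/r$ in each
homology group is additive on wedges. If $r$ does not divide $n$, this number
vanishes on the coefficient of $x_1\cdots x_N$ on the right of (\ref{eq_Main}). Hence
it vanishes on the left.
\qed

% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&
\section{Configuration spaces of trees and tree-like graphs}\label{sec_Trees}
% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&

We now evaluate $E(G)$. Fix a field $k$. In this section $\cl{\,\cdot\,}$ and $E$
denote Poincar\'e series over $k$, and cubes are cubes of graded vector spaces.

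By Lemma~\ref{lem_Queue}, $E(G)=\eps(Y(G))$, where $Y(G)$ is built from the depot
data at all vertices of $G$. Write $S=k[\Mon]$ for the polynomial algebra on the
colors, and $T=k[\Wd]$ for the free algebra. Then
\[
Y(G)(\emptyset)=\bigotimes_{u}S\otimes\bigotimes_{e}T .
\]
If $x$ is in transit on a half-edge $h$ at $u$, the map $\del_u$ multiplies by
$x_h-x_u$. Here $x_u$ is the variable $x$ in the factor $S$ belonging to $u$, and
$x_h$ is left or right multiplication by the letter $x$ in the factor $T$ belonging
to the edge of $h$.

Choose a root vertex $v$. Let $\bar Y(G)$ be the cube obtained by setting the
variables $x_v$ equal to zero, and view it as a map $\del_v:\bar Y_1\to\bar Y_0$. For
$A\subset Z$ with $v\notin Z$, define
\[
Q_{Z,A}:={\rm coker}\bigl(H_*(\Tot(\bar Y_1)_{Z,A})\to
H_*(\Tot(\bar Y_0)_{Z,A})\bigr).
\]

\begin{lemma}\label{lem_Root}
We have $E(G)=(1+q)\,\sigma\,\Phi(G)$, where
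\[
\Phi(G):=\sum_{A\subset Z\not\ni v}(-1)^{|A|}q^{|Z|}\cl{Q_{Z,A}}.
\]
In particular, $\Phi(G)$ does not depend on the root.
\end{lemma}
\pf
Consider the algebra automorphism of $Y(G)(\emptyset)$ which fixes each $x_v$, and
subtracts $x_v$ from each $x_u$ with $u\neq v$ and from each letter $x$ on each edge.
It commutes with multiplication by $x_h-x_u$ for $u\neq v$. It carries multiplication
by $x_h$ to multiplication by $x_h-x_v$. It therefore gives an isomorphism of cubes
$S\otimes\bar Y(G)\cong Y(G)$, and so $E(G)=\sigma\,\eps(\bar Y(G))$.

Let $K$ and $Q$ be the kernel and cokernel of the map induced on homology by the map
$f$ in (\ref{eq_Triple}). Over a field, that expression equals
\[
\cl{Q}+q\cl{K}+q\bigl(\cl{Q}-\cl{K}\bigr)=(1+q)\cl{Q}.
\]
Summing over the triples proves the lemma.
\qed

The {\em blocks} of a graph are its loops and its maximal loopless connected
subgraphs which have an edge and no cut vertex.

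\begin{thm}\label{thm_Blocks}
If $G$ has $c$ components, then
\[
E(G)=\bigl((1+q)\sigma\bigr)^{c}\prod_{B}\Phi(B),
\]
the product being taken over the blocks $B$ of $G$.
\end{thm}
\pf
By the K\"unneth formula, $E$ is multiplicative on disjoint unions. A single vertex
has $\Phi=1$. It remains to show that $\Phi(G)=\Phi(G')\Phi(G'')$ when $G$ is the
union of subgraphs $G'$ and $G''$ which meet in one vertex $v$.

Root all three graphs at $v$. Since the depot at $v$ has been removed, the two sides
interact only through the rule that one point at a time is in transit at $v$. That is,
\[
\bar Y_0=\bar Y_0'\otimes\bar Y_0'',\qquad
\bar Y_1=(\bar Y_1'\otimes\bar Y_0'')\oplus(\bar Y_0'\otimes\bar Y_1''),
\]
and $\del_v$ acts on the first or the second factor accordingly. By the K\"unneth
formula and right exactness of the tensor product, $Q_{Z,A}$ is the tensor product of
the corresponding cokernels for $G'$ and $G''$. The sum defining $\Phi(G)$ thus factors.
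\qed

Let $\Theta_d$ be the graph with two vertices joined by $d$ edges. Define
\begin{eqnarray*}
g_1&=&(1-t)\,\ex^t,\\
g_2&=&(1-t)^2\,\ex^t,\\
g_3&=&1-2t+\tfrac12t^2+\tfrac23t^3+\tfrac1{12}t^4,\\
g_4&=&1-3t+\tfrac52t^2+\tfrac13t^3,\\
g_d&=&1-(d-1)t+\tfrac12(d^2-3d+1)t^2\qquad(d\geq5).
\end{eqnarray*}

\begin{lemma}\label{lem_Theta}
A loop has $\Phi=1$. The labeled series of $\Phi(\Theta_d)$ is $1+q\,g_d$, for every
field $k$. For $d\leq2$ we have, in all colors, $\Phi(\Theta_d)=1+q(1-p)^d\sigma$.
\end{lemma}
\pf
For a loop, $\bar Y_0=T$ and the image of $\del_v$ is spanned by the nonempty words.
So $\Phi=1$.

Let $\Theta_d$ have root $v$ and second vertex $w$. Let $R=k[\Aa_v]$, which acts at the
half-edges at $v$. The cube $\bar Y_0$ is a single arrow $\del_w:P_1\to P_0$ of free
left $R$-modules. Its cokernel is $S$, with $x_h$ acting as $x$. Call its kernel
$\Omega$. Each $Q_{Z,A}$ is obtained by applying $k\otimes_R-$ to the homology of the
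corresponding face of $\bar Y_0$. Since $k\otimes_RS=k$, this gives
\[
\Phi(\Theta_d)=1+q\bigl(\cl{k\otimes_R\Omega}-\cl{k\otimes_RP_1}+\cl{k\otimes_RP_0}\bigr).
\]
The complex $k\otimes_R\Omega\to k\otimes_RP_1\to k\otimes_RP_0$ has homology
$\Tor^R_j(k,S)$ for $j=2,1,0$. So the coefficient of $q$ is
$\cl{\Tor_0}-\cl{\Tor_1}+\cl{\Tor_2}$, with each term counted by its color degree only.

Over $T$, the module $k$ has the free resolution $kX\otimes T\to T$. Hence these Tor
groups are the homology of a complex $(k\oplus kX)^{\otimes d}\otimes S$ of length $d$.
If $d\leq2$, the alternating sum is the Euler characteristic $(1-p)^d\sigma$ of this
complex.

Let $d\geq3$. In degree $x_1\cdots x_n$, a basis of the complex is given by the partial
matchings between the $d$ half-edges and the $n$ labels. These are the simplices of the
chessboard complex $\Delta_{d,n}$, so $\Tor_j$ is $\tilde H_{j-1}(\Delta_{d,n};k)$ in
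this degree. The cases $n=0$ and $n=1$ contribute $1-(d-1)t$. For $n=2$ we have a
connected graph with $2d$ vertices and $d(d-1)$ edges, so $b_1=d^2-3d+1$.

By \cite{BLVZ94}, $\Delta_{d,n}$ is $(\nu-2)$-connected, where
$\nu=\min\{d,n,\lfloor(d+n+1)/3\rfloor\}$. For $d,n\geq3$ it is therefore connected,
and it is simply connected once $d+n\geq8$. Of the remaining cases, $\Delta_{3,3}$
collapses onto a graph with $b_1=4$, and $\Delta_{3,4}\cong\Delta_{4,3}$ is a torus.
These values give $g_d$.
\qed

\begin{thm}\label{thm_Closed}
Suppose that no simple cycle of $\Ga$ passes through more than two essential vertices.
Let $c(Z)$ be the number of components of $G_Z$, and let $m(u,w)$ be the number of
edges joining $u$ and $w$. Then $H_*(\Cs^N(\Ga);\zed)$ is torsion-free for all $N$, and
\[
P_\Ga(q,t)=\sum_{Z\subset W}
\frac{q^{|Z|}\prod_{v\in Z}\bigl((d_v-1)t-1\bigr)}{(1-t)^{\Lambda(Z)}}
\,\bigl((1+q)\ex^t\bigr)^{c(Z)}\prod_{\{u,w\}}\bigl(1+q\,g_{m(u,w)}\bigr),
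\]
where the last product is over the pairs of distinct adjacent vertices of $G_Z$.
\end{thm}
\pf
A block with at least three vertices contains a cycle through at least three of them.
So every block of $G_Z$ is a loop or some $\Theta_d$. The formula now follows from
Theorem~\ref{thm_Main}, Theorem~\ref{thm_Blocks} and Lemma~\ref{lem_Theta}. It does not
depend on the field, so there is no torsion.
\qed

\begin{cor}\label{cor_Tree}
If $\Ga$ is a tree, possibly with loops attached, then
\[
P_\Ga(q,t)=\sum_{Z\subset W}
\frac{q^{|Z|}\prod_{v\in Z}\bigl((d_v-1)t-1\bigr)}{(1-t)^{\Lambda(Z)}}
\,\bigl((1+q)\ex^t\bigr)^{c(Z)}\bigl(1+q(1-t)\ex^t\bigr)^{V-|Z|-c(Z)} .
\]
With $p$ and $\sigma$ in place of $t$ and $\ex^t$, the same expression gives the Betti
numbers of all the spaces $\Cs^\alpha(\Ga)$. Over $\rat$ it is the Frobenius
characteristic of the homology of the spaces $\Cs^N(\Ga)$.
\end{cor}
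\pf
Apart from loops, $G_Z$ is a forest with $V-|Z|-c(Z)$ edges. Apply the same three
results, using the case $d=1$ of Lemma~\ref{lem_Theta} in all colors. The coefficient of
$\alpha$ in a Frobenius characteristic is the dimension of the invariants of the
corresponding Young subgroup, which here is a Betti number of $\Cs^\alpha(\Ga)$.
\qed

Each summand in Corollary~\ref{cor_Tree} is a product of weights attached to the vertices
and edges of the tree. The sum can thus be evaluated from the leaves inward, without
listing the $2^V$ subsets.

By Theorems~\ref{thm_Main} and \ref{thm_Blocks}, all that remains of the problem of
computing Betti numbers is the following.

\begin{question}
What is $\Phi(B)$ for a block $B$ with at least three vertices? The cycles would settle
all cactus graphs.
\end{question}

% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&
\section{Examples}\label{sec_Ex}
% &&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&&

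{\sc example 1:} For the star with $K\geq3$ edges,
\[
P_\Ga=(1+q)\,\ex^t+q\,\frac{(K-1)t-1}{(1-t)^K}.
\]
Hence $b_1=1+(NK-2N-K+1)(N+K-2)!/(K-1)!$, which is Ghrist's formula. For a circle with
one edge attached, take $K=3$ and lower the exponent of $1-t$ to two. This gives $b_1=3$
for $N=2$, again as in \cite{Ghr01}.

\medskip\noindent
{\sc example 2:} For the H-graph, the coefficients of $q$ and $q^2$ are
\[
\ex^t+(1-t)\ex^{2t}+\frac{2(2t-1)\,\ex^t}{(1-t)^2}
\qquad\mbox{and}\qquad
(1-t)\Bigl(\ex^t+\frac{2t-1}{(1-t)^3}\Bigr)^2 .
\]
For $N=2,3,4$ we obtain $b_1=3,31,247$ and $b_2=0,0,6$. The six two-dimensional classes
are the tori of \cite[Example 3c]{Ghr01}. The groups listed in Examples 3b and 3c of the
arXiv version of that paper have $b_1=25$ and $207$. Those values need correction, since
the Euler characteristics are $-30$ and $-240$ by Gal's formula.

\medskip\noindent
{\sc example 3:} Let $\Ga$ be any tree, and let $\ell_v$ be the number of leaves adjacent
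to $v$. Only the sets with $|Z|\leq1$ contribute to the first Betti number, and
\[
\sum_Nb_1(\Cs^N(\Ga))\frac{t^N}{N!}=\ex^t+(V-1)(1-t)\,\ex^{2t}
+\sum_{v\in W}\frac{\bigl((d_v-1)t-1\bigr)\,\ex^{(d_v-\ell_v)t}}{(1-t)^{\ell_v}}.
\]
For unlabeled points, the homology of a tree depends only on its valencies \cite{Ram18}.
This fails for labeled points. There are two trivalent trees with $V=4$, and their series
differ by
\[
(2t-1)\,\ex^t\Bigl(\frac1{1-t}-\ex^t\Bigr)^2=-\frac{t^4}{4}+\cdots .
\]
So their first Betti numbers differ by six when $N=4$.

\medskip\noindent
{\sc example 4:} For $\Ga=\Theta_d$ with $d\geq3$, the coefficient of $q$ is
$\ex^t\bigl(g_d+2(d-1)t-1\bigr)$. Thus
\begin{eqnarray*}
b_1(\Cs^N(\Theta_3))&=&2N+\binom N2+4\binom N3+2\binom N4,\\
b_1(\Cs^N(\Theta_4))&=&3N+5\binom N2+2\binom N3 .
\end{eqnarray*}
For three points on $\Theta_4$, Theorem~\ref{thm_Closed} gives the Betti numbers $1,26,1$.
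This agrees with the known fact that $\Cs^3(\Theta_4)$ is homotopy equivalent to a closed
surface of genus 13 (see \cite{KP12,CL18}).

\end{document}
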